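# $C^{1,\alpha}$-Regularity up to the Boundary for Sub-elliptic Conormal Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded weak solutions of quasilinear conormal (Neumann) problems, built on Hörmander vector fields of any step, have Hölder continuous horizontal gradient up to the non-characteristic boundary. The growth conditions are of Orlicz type and include the $p$-Laplacian for all $1<p<\infty$. The boundary need only be $C^{1,\alpha}$ in the intrinsic sense. Examples in the first Heisenberg group show that, for every $p$, the conclusion can fail at characteristic points.

## 1. Introduction

In Euclidean spaces, the regularity of the gradient for conormal problems is well understood. After the work of Ladyzhenskaya–Ural'tseva [LU] on non-degenerate equations, Lieberman [L1] proved $C^{1,\beta}$-regularity up to the boundary for equations of $p$-Laplacian type. The more general growth conditions of [L2] have recently been treated at the boundary by Antonini [A].

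Our aim is to prove the sub-elliptic counterpart of this theorem. Let $X_1,\dots,X_m$ be smooth vector fields on a domain $\mathcal O\subset\mathbb R^n$, $n\ge2$, whose commutators of length at most $s$ span $\mathbb R^n$ at every point. We write $\mathfrak Xu=(X_1u,\dots,X_mu)$ and denote the Carnot–Carathéodory distance by $d$. Hölder spaces refer to $d$, and $C^{1,\alpha}$ consists of the continuous functions with horizontal gradient in $C^{0,\alpha}$. Given $\rho\in C^{1,\alpha}(\mathcal O)$, $0<\alpha\le1$, we set
$$\Omega=\{\rho>0\},\qquad \Gamma=\{\rho=0\},\qquad\overline\Omega=\Omega\cup\Gamma .$$
The boundary is *non-characteristic* if $\mathfrak X\rho\ne0$ on $\Gamma$, and then $\nu=-\mathfrak X\rho/|\mathfrak X\rho|$ is its horizontal outer normal. We study the problem
$$\begin{cases}\sum_iX_i^*A_i(x,u,\mathfrak Xu)=B(x,u,\mathfrak Xu)&\text{in }\Omega,\\ \langle A(x,u,\mathfrak Xu),\nu\rangle=\psi(x,u)&\text{on }\Gamma,\end{cases}\tag{1.1}$$
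where $X_i^*$ is the formal adjoint of $X_i$.

The growth is governed by a positive function $g\in C^1(0,\infty)$ with $g(1)=1$ and
$$\delta\le tg'(t)/g(t)\le g_0,\qquad\text{where }0<\delta\le1\le g_0 .\tag{1.2}$$
Put $F(t)=g(t)/t$ and $G(t)=\int_0^tg$. The $p$-Laplacian corresponds to $g(t)=t^{p-1}$. We assume that $A(x,z,\xi)$ is continuous, is $C^1$ in $\xi\neq0$, and satisfies
$$\langle D_\xi A\,\zeta,\zeta\rangle\ge L^{-1}F(|\xi|)|\zeta|^2,\qquad |D_\xi A|\le LF(|\xi|).\tag{1.3}$$
No symmetry of $D_\xi A$ is needed. The function $B$ is Borel, and for $x,y\in\overline\Omega$ and $z,w\in[-M,M]$ we require
$$\begin{aligned}&|A(x,z,\xi)-A(y,w,\xi)|\le L'g(1+|\xi|)\,\big(d(x,y)+|z-w|\big)^\alpha,\\ &|\psi(x,z)-\psi(y,w)|\le L'\big(d(x,y)+|z-w|\big)^\alpha,\\ &|B(x,z,\xi)|\le L'G(1+|\xi|),\qquad |A(x,z,0)|+|\psi(x,z)|\le L'.\end{aligned}\tag{1.4}$$

For sub-elliptic quasilinear equations, gradient regularity has been studied in the interior. Capogna [C] treated quadratic growth in Carnot groups. In the Heisenberg group, the $p$-Laplacian was settled by Zhong [Z] and Mukherjee–Zhong [MZ], and the growth (1.2) by Mukherjee [M]. Citti–Mukherjee [CM] covered Hörmander vector fields of step two.

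At the boundary, Schauder estimates are known for the linear Dirichlet problem at non-characteristic points, see Jerison [J1], Baldi–Citti–Cupini [BCC] and Banerjee–Garofalo–Munive [BGM]. For linear Neumann problems we refer to Orponen–Villa [OV], and for general linear problems with smooth data to Street [St]. For the nonlinear Neumann problem, existence and uniqueness were shown by Nhieu [N]. We know of no gradient bound up to the boundary when $p\ne2$, even for a vertical half-space in the first Heisenberg group $\mathbb H^1$. Our main result is the following.

**Theorem 1.1.** *Let $\Gamma$ be non-characteristic, assume (1.2)–(1.4), and let $u\in HW^{1,G}(\Omega)$ be a weak solution of (1.1) with $|u|\le M$. There is $\beta=\beta(m,s,\delta,g_0,L,\alpha)\in(0,1)$ such that $u$ and $\mathfrak Xu$ extend continuously to $\overline\Omega$ and, for every compact $K\subset\overline\Omega$,*
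$$\|\mathfrak Xu\|_{C^{0,\beta}(K)}\le C .$$
*Here $C$ depends only on the vector fields and on $\rho,K,\delta,g_0,L,L',\alpha,M$.*

No Euclidean differentiability of $\Gamma$ is assumed. For general step there is no interior estimate that we could quote (see the open problems in [CCZ]), so the proof treats interior and boundary points together. It rests on a Liouville theorem, for which the notation is fixed in Section 2.

**Theorem 1.2.** *Let $\mathbb G$ be a Carnot group and let $D$ be $\mathbb G$ or a vertical half-space. Let $A=A(\xi)$ satisfy (1.2) and (1.3), and let $w\in C(\overline D)$ be a local weak solution of (1.1) in $D$ with $B=\psi=0$. There is $\sigma=\sigma(\mathbb G,\delta,g_0,L)>0$ such that, if*
$$\operatorname*{osc}_{D\cap B_2(x)}w\le C(1+\|x\|)^\sigma\qquad\text{for all }x\in\overline D,\tag{1.5}$$
*then the horizontal gradient of $w$ is constant.*

The last result shows that the non-characteristic hypothesis cannot be dropped. In $\mathbb H^1$ we take $X_1=\partial_x-\frac y2\partial_t$ and $X_2=\partial_y+\frac x2\partial_t$.

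**Theorem 1.3.** *Consider (1.1) near the origin of $\mathbb H^1$, with $A=|\xi|^{p-2}\xi$ and $B=\psi=0$.*

1. *For every $1<p<\infty$, there is a bounded weak solution in $\{t+xy/2+x^2>0\}$ whose horizontal gradient has no limit at the origin.*
2. *For $p=2$, there is a bounded weak solution in $\{t>0\}$ with $|\mathfrak Xu(0,0,t)|=t^{-\gamma}$ for some $\gamma\in(0,1/2)$.*

To prove Theorem 1.2, we remove the dependence of $w$ on the higher layers of $\mathbb G$ one at a time, starting from the top as in [C]. The test function is a double truncation. This device goes back to Tolksdorf [T] and Lieberman [L1], and was used in the Heisenberg group in [MZ, M]. We apply it to a vertical difference of $w$ rather than to a derivative, so that no commutators or boundary terms appear. Theorem 1.1 then follows by a blow-up in the manner of Simon [Si], using shifted Young functions as in Diening–Ettwein [DE]. Compactness arguments for the linear Dirichlet problem appear in [BGM].

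Section 2 collects the preliminaries, and Section 3 gives the Hölder continuity of solutions. Theorem 1.2 is proved in Section 4, Theorem 1.1 in Section 5, and Theorem 1.3 in the Appendix.

## 2. Preliminaries

### 2.1. Young functions and monotone fields

We need classes that are closed under limits. Let $\mathcal G$ be the set of $g:[0,\infty)\to[0,\infty)$ with $g(1)>0$ and
$$\lambda^\delta g(t)\le g(\lambda t)\le\lambda^{g_0}g(t)\qquad(\lambda\ge1,\ t\ge0).\tag{2.1}$$
For $C^1$ functions this is (1.2). The primitives of $g,h\in\mathcal G$ are always denoted by $G,H$. We have $G(t)\approx tg(t)$, and $G$ satisfies (2.1) with exponents $1+\delta$ and $1+g_0$. Young's inequality takes the form
$$t'g(t)\le\theta G(t)+C\theta^{-g_0}G(t')\qquad(0<\theta\le1).\tag{2.2}$$

Let $\mathcal M(g,L)$ be the set of maps $a:\mathbb R^m\to\mathbb R^m$ such that, for $\xi\ne\zeta$,
$$\begin{aligned}\langle a(\xi)-a(\zeta),\xi-\zeta\rangle&\ge L^{-1}F(|\xi|+|\zeta|)|\xi-\zeta|^2,\\ |a(\xi)-a(\zeta)|&\le LF(|\xi|+|\zeta|)|\xi-\zeta| .\end{aligned}\tag{2.3}$$
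This class is invariant under addition of constant vectors. Since $\int_0^1F(|\zeta+t(\xi-\zeta)|)\,dt\approx F(|\xi|+|\zeta|)$, see [DE], condition (1.3) gives $A(x,z,\cdot)\in\mathcal M(g,L_1)$ with $L_1=L_1(\delta,g_0,L)$.

**Lemma 2.1.** *Given $g\in\mathcal G$, $a\in\mathcal M(g,L)$, $\xi\in\mathbb R^m$ and $\varepsilon>0$, put*
$$\kappa=\varepsilon F(|\xi|+\varepsilon),\qquad h(t)=\frac{\varepsilon tF(|\xi|+\varepsilon t)}{\kappa},\qquad b(\zeta)=\frac{a(\xi+\varepsilon\zeta)-a(\xi)}{\kappa}.$$
*Then $h\in\mathcal G$ and $h(1)=1$. With $T=1+|\zeta|+|\zeta'|$, $0<\theta\le1$ and constants depending on $\delta,g_0,L$, we have*
$$\langle b(\zeta),\zeta\rangle\ge cH(|\zeta|),\qquad|b(\zeta)-b(\zeta')|\le C\big(|\zeta-\zeta'|/T\big)^\delta h(T),\tag{2.4}$$
$$|\zeta-\zeta'|\le\theta T+C\theta^{-g_0}\langle b(\zeta)-b(\zeta'),\zeta-\zeta'\rangle.\tag{2.5}$$
*Every sequence $(h_j,b_j)$ of such pairs has a locally uniformly convergent subsequence. For its limit $(h,b)$ there are $\zeta_0\in\mathbb R^m$ and $\bar g\in\mathcal G$, comparable to $h$ on $[1,\infty)$, such that $b(\cdot-\zeta_0)\in\mathcal M(\bar g,2^{g_0}L)$.*

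*Proof.* We have $h\in\mathcal G$ because $\delta\le1\le g_0$. The first inequality of (2.4) follows from $|\xi|+|\xi+\varepsilon\zeta|\approx|\xi|+\varepsilon|\zeta|$.

Let $S=|\xi|+\varepsilon T$, $S'=|\xi+\varepsilon\zeta|+|\xi+\varepsilon\zeta'|$ and $\vartheta=|\zeta-\zeta'|/T$. From $\varepsilon|\zeta-\zeta'|\le S'\le2S$ and $S\le S'+2\varepsilon T$ we get $\vartheta/3\le S'/S\le2$. Hence
$$c\vartheta^{g_0-1}\le F(S')/F(S)\le C\vartheta^{\delta-1}.$$
This gives the second inequality of (2.4), and also $\langle b(\zeta)-b(\zeta'),\zeta-\zeta'\rangle\ge c\vartheta^{g_0}|\zeta-\zeta'|$. Separating the cases $\vartheta\le\theta$ and $\vartheta>\theta$ yields (2.5).

Compactness follows from (2.1) and (2.4). If $|\xi_j|/\varepsilon_j\to\infty$, then $h(t)=t$ and $S'/(|\xi_j|+\varepsilon_j)\to2$, so we take $\bar g(t)=t$ and $\zeta_0=0$. Otherwise we may assume that $\xi_j/\varepsilon_j\to\zeta_0$ and that $g_j(\varepsilon_jt)/\kappa_j$ converges to some $\bar g\in\mathcal G$. Then (2.3) passes to the limit, and $h(t)=t\,\bar g(|\zeta_0|+t)/(|\zeta_0|+t)$. ∎

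### 2.2. Weak solutions

The space $HW^{1,G}(\Omega)$ consists of the $u\in L^G(\Omega)$ whose distributional gradient $\mathfrak Xu$ lies in $L^G(\Omega)$. A *test function* is a bounded $\varphi\in HW^{1,G}(\Omega)$ that vanishes outside a compact subset of $\mathcal O$. It need not vanish on $\Gamma$. We call $u$ a weak solution of (1.1) if, for all test functions,
$$\int_\Omega\langle A(x,u,\mathfrak Xu),\mathfrak X\varphi\rangle\,dx=\int_\Omega B(x,u,\mathfrak Xu)\varphi\,dx+\int_\Gamma\psi(x,u)\varphi\,dS.\tag{2.6}$$
Here
$$\int_\Gamma f\,dS=\lim_{\theta\to0}\frac1\theta\int_{\{\theta<\rho<2\theta\}}f\,|\mathfrak X\rho|\,dx .$$
On a smooth boundary, this is the usual integral with respect to the horizontal perimeter.

To see that the limit exists, integrate the divergence of $\varphi\min\{(\rho/\theta-1)^+,1\}X_i$ and let $\theta\to0$. This gives Green's formula
$$\int_\Gamma\varphi\,\nu_i\,dS=\int_\Omega(X_i\varphi+\varphi\operatorname{div}X_i)\,dx.\tag{2.7}$$
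Suppose $\varphi$ is supported in a small ball on which $\langle\nu,e\rangle\ge1/2$ for a unit vector $e$. Applying (2.7) to $|\varphi|$, we obtain, at first for the upper limit,
$$\int_\Gamma|\varphi|\,dS\le C\int_\Omega(|\mathfrak X\varphi|+|\varphi|)\,dx.\tag{2.8}$$
For continuous $k(x,z)$, approximate $k/\langle\nu,e\rangle$ uniformly by smooth functions. Then (2.7) and (2.8) show that $\int_\Gamma k(x,u)\varphi\,dS$ exists.

**Remark 2.2.** By the Hahn–Banach theorem, a linear functional on test functions that is bounded by $\int_\Omega(k_1|\mathfrak X\varphi|+k_2|\varphi|)$ can be written as $\int_\Omega(\langle\mathbf f,\mathfrak X\varphi\rangle+f\varphi)$, with $|\mathbf f|\le k_1$ and $|f|\le k_2$.

### 2.3. Carnot groups and lifting

Let $\mathbb G$ be a Carnot group of rank $m\ge2$, identified with its Lie algebra $V_1\oplus\dots\oplus V_s$. We denote its left-invariant horizontal gradient by $\mathfrak Y=(Y_1,\dots,Y_m)$, its dilations by $\Delta_r$ and its homogeneous dimension by $Q$. We write $\|y\|=d_{\mathbb G}(0,y)$. The projection $\pi:\mathbb G\to V_1=\mathbb R^m$ is a homomorphism. A *vertical half-space* is a set $\{\langle\nu,\pi y\rangle<t_0\}$ with $|\nu|=1$.

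By the theorem of Rothschild–Stein [RS], near any point the $X_i$ lift to vector fields $\tilde X_i=X_i+\sum_k\lambda_{ik}(x,t)\partial_{t_k}$ that are free up to step $s$ and satisfy Hörmander's condition. If $\tilde\varphi$ is a test function in the lifted variables, then $\varphi=\int\tilde\varphi\,dt$ is a test function, and
$$X_i\varphi=\int\big(\tilde X_i\tilde\varphi+\tilde\varphi\operatorname{div}_t\lambda_i\big)\,dt .\tag{2.9}$$
So $u$, regarded as independent of $t$, solves the lifted problem with the same $\rho,A,\psi$ and with $B-\sum A_i\operatorname{div}_t\lambda_i$ in place of $B$. Horizontal curves project and lift with the same length. Hence the hypotheses of Theorem 1.1 lift, with a larger $L'$, and its conclusion descends.

We therefore assume that the vector fields are free, and we work near a fixed $x_0\in\overline\Omega$. All balls $B_r(x)$ have centre near $x_0$ and small radius. With $\mathbb G$ the free Carnot group of rank $m$ and step $s$, the following facts hold.

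**(G1)** There is a smooth family of charts $\Theta_x$ into $\mathbb G$ with $\Theta_x(x)=0$ and $\|\Theta_x(y)\|\approx d(x,y)$. In particular $|B_r(x)|\approx r^Q$. In the charts $\Theta_{x,r}=\Delta_{1/r}\circ\Theta_x$, the fields $rX_i$ converge to $Y_i$ in $C^\infty_{\rm loc}$ as $r\to0$, uniformly in $x$. See [RS, NSW].

**(G2)** The functions $\ell_{x,\xi}=\langle\xi,\pi\Theta_x(\cdot)\rangle$ satisfy $|\mathfrak X\ell_{x,\xi}(y)-\xi|\le C|\xi|\,d(x,y)$. This follows from (G1).

**(G3)** Let $r_j\to0$, and let $d_j$ be the distance $d/r_j$ read in the chart $\Theta_{x_j,r_j}$. If $y_j\to y$ and $y'_j\to y'$, then $\limsup d_j(y_j,y_j')\le d_{\mathbb G}(y,y')$.

**(G4)** The Poincaré inequality $\int_{B_r}|f-f_{B_r}|\le Cr\int_{B_r}|\mathfrak Xf|$ holds, see [J2].

For (G3), follow from $y_j$ the controls of a geodesic from $y$ to $y'$. The endpoints tend to $y'$. By the proof of Chow's theorem, some composition of arbitrarily short horizontal flows from $y'$ is a submersion onto a neighbourhood of $y'$. This property is stable under smooth convergence of the fields, and it closes the remaining gap.

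In any Carnot group, (G1)–(G4) hold at all scales with $\Theta_x(y)=x^{-1}y$.

We may assume $C^{-1}\le|\mathfrak X\rho|\le C$ near $x_0$. Indeed, if $x_0\in\Omega$, we shrink $\mathcal O$ and replace $\rho$ by $1+\ell_{x_0,e_1}$. For $x\in\overline\Omega$ we write $\Omega_r=\Omega_r(x)=\Omega\cap B_r(x)$.

**Lemma 2.3.** *For $x\in\overline\Omega$ and small $r$, we have $|\Omega_r|\approx r^Q$ and*
$$\operatorname*{osc}_{\Omega_r}\ell_{x,\xi}\ge cr|\xi| .\tag{2.10}$$
*Moreover, there are $\lambda,\chi>1$ such that, for $f\in HW^{1,1}(\Omega_{\lambda r})$,*
$$\int_{\Omega_r}|f-f_{\Omega_r}|\le Cr\int_{\Omega_{\lambda r}}|\mathfrak Xf|,\tag{2.11}$$
*and, if $f$ vanishes outside a compact subset of $B_r(x)$,*
$$\Big(r^{-Q}\int_{\Omega_r}|f|^\chi\Big)^{1/\chi}\le Cr^{-Q}\int_{\Omega_r}(r|\mathfrak Xf|+|f|).\tag{2.12}$$

*Proof.* Let $\phi_t$ be the flow of $V=-\sum\nu_i(x)X_i$. Near $x$ we have $V\rho\ge c$, and $\rho$ is Lipschitz for $d$. So for small $t>0$ the flow maps $\Omega_r$ into $\Omega$, and $B_{c_1t}(\phi_tx)\subset\Omega$ for some $c_1\le1$. Taking $t=r/2$, we find a ball of radius $c_1r/2$ inside $\Omega_r$. This gives the volume bound and, by (G2), also (2.10).

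There is $N$ such that, for all small $r$,
$$\phi_{Nr}(B_r(x))\subset B':=B_{c_1Nr}(\phi_{Nr}x).$$
Otherwise this fails along sequences with $N_j\to\infty$ and $N_jr_j\to0$. In the charts $\Theta_{x_j,N_jr_j}$, the balls $B_{r_j}(x_j)$ shrink to the origin and the flows subconverge. This contradicts (G3).

For almost every $y\in\Omega_r$,
$$|f(y)-f_{B'}|\le\int_0^{Nr}|\mathfrak Xf|(\phi_ty)\,dt+|f(\phi_{Nr}y)-f_{B'}| .$$
The Jacobians of $\phi_t$ are comparable to one, so integration and (G4) give (2.11). Finally, on an Ahlfors $Q$-regular space, (2.11) improves to a $(\chi,1)$-Poincaré inequality for $\chi<Q/(Q-1)$, see [HK, Theorem 5.1]. This implies (2.12). ∎

By translation and dilation, the lemma holds at all scales in a Carnot group and in its vertical half-spaces, with constants depending only on the group.

## 3. Hölder continuity up to the boundary

The next lemma is obtained by De Giorgi's method, as in [LU]. We include the proof because the constants must be uniform over $h\in\mathcal G$.

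**Lemma 3.1.** *Let $h\in\mathcal G$, $\varepsilon>0$, and let $v\in HW^{1,H}(\Omega_R)$ be bounded. Suppose that $\int_\Omega\langle\mathbf a,\mathfrak X\varphi\rangle=\int_\Omega f\varphi$ for all test functions supported in $B_R$, where*
$$\begin{gathered}\langle\mathbf a,\mathfrak Xv\rangle\ge\Lambda^{-1}H(|\mathfrak Xv|)-\Lambda H(\varepsilon),\qquad|\mathbf a|\le\Lambda h(\varepsilon+|\mathfrak Xv|),\\ |f|\operatorname*{osc}_{\Omega_R}v\le\Lambda H(\varepsilon+|\mathfrak Xv|).\end{gathered}$$
*Then, for $0<r\le R$,*
$$\int_{\Omega_{R/2}}H(|\mathfrak Xv|)\le CR^QH\Big(\varepsilon+\frac1R\operatorname*{osc}_{\Omega_R}v\Big),\qquad\operatorname*{osc}_{\Omega_r}v\le C\Big(\frac rR\Big)^\tau\Big(\operatorname*{osc}_{\Omega_R}v+\varepsilon R\Big).$$
*The constants $C$ and $\tau\in(0,1)$ depend only on $\Lambda,\delta,g_0$ and the constants of Lemma 2.3.*

*Proof.* Let $U(k,r)=\Omega_r\cap\{v>k\}$ and $w=(v-k)^+$, where $k\ge\inf v$. Let $\eta$ be a Lipschitz cut-off function between $B_{r'}$ and $B_r$. We test with
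$$\varphi=\eta^{1+g_0}(e^{\mu w}-1)/\mu,\qquad \mu=C_0/\operatorname{osc}v .$$
If $C_0=C_0(\Lambda,g_0)$ is large, the gradient part of the term with $f$ is absorbed by the coercive term, and $1\le e^{\mu w}\le e^{C_0}$. For the term with $\mathfrak X\eta$ we use (2.2), with $\theta\eta$ in place of $\theta$. The result is
$$\int_{U(k,r')}H(|\mathfrak Xv|)\le CH(P)|U(k,r)|,\qquad P=\varepsilon+\frac{\sup_{\Omega_r}w}{r-r'} .$$
This contains the first assertion. As $H(t)/H(P)\ge(t/P)^{1+\delta}$ for $t\ge P$, it also gives
$$\int_{U(k,r')}|\mathfrak Xv|^{1+\delta}\le CP^{1+\delta}|U(k,r)|.\tag{3.1}$$

Now let $4\lambda r\le R$, $\omega=\operatorname{osc}_{\Omega_{4\lambda r}}v$ and $k_i=\sup_{\Omega_{4\lambda r}}v-2^{-i}\omega$. Replacing $v$ by $-v$ if necessary, we have $v\le k_1$ on half of $\Omega_{2r}$. Suppose that $\varepsilon r\le2^{-N}\omega$, with $N$ to be chosen.

For some $1\le i<N$, the set $\Omega_{2\lambda r}\cap\{k_i<v<k_{i+1}\}$ has measure at most $Cr^Q/N$. Apply (2.11) to $\min\{(v-k_i)^+,k_{i+1}-k_i\}$, and then Hölder's inequality and (3.1). We get
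$$|U(k_N,2r)|\le CN^{-\delta/(1+\delta)}r^Q.$$
Put $l_i=k_{N+1}-2^{-N-1-i}\omega$ and $y_i=r^{-Q}|U(l_i,r+2^{-i}r)|$. Applying (2.12) to $(v-l_i)^+$ times a cut-off function, and using (3.1), we obtain $y_{i+1}\le(C4^iy_i)^\chi$. Fix $N$ so large that $y_0$ is small enough to force $y_i\to0$. Then $v\le k_{N+1}$ in $\Omega_r$.

In every case, therefore, $\operatorname{osc}_{\Omega_r}v\le(1-2^{-N-1})\omega+2^N\varepsilon r$. Iteration finishes the proof. ∎

**Corollary 3.2.** *Under the hypotheses of Theorem 1.1, $u\in C^{0,\tau}$ in $\overline\Omega$ near $x_0$, with $\tau$ and the norm controlled by the data.*

*Proof.* By (2.8) and Remark 2.2, the boundary term in (2.6) equals $\int_\Omega(\langle\mathbf f,\mathfrak X\varphi\rangle+f\varphi)$ with bounded $\mathbf f$ and $f$. Apply Lemma 3.1 with $h=g$ and $\varepsilon=1$. ∎

## 4. The Liouville theorem

We restate Theorem 1.2 in the slightly more general form needed later. We write $D_r(x)=D\cap B_r(x)$ and $D_r=D_r(0)$.

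**Theorem 4.1.** *Let $D$ be $\mathbb G$ or a vertical half-space, and let $g\in\mathcal G$ and $a\in\mathcal M(g,L)$. Suppose that $w\in C(\overline D)$, that $\mathfrak Yw\in L^G$ on bounded subsets of $D$, and that*
$$\int_D\langle a(\mathfrak Yw),\mathfrak Y\varphi\rangle=0\qquad\text{for all }\varphi\in C_0^\infty(\mathbb G).\tag{4.1}$$
*There is $\sigma=\sigma(\mathbb G,\delta,g_0,L)>0$ such that (1.5) implies that $\mathfrak Yw$ is constant.*

In the half-space case we translate, so that $D=\{\langle\nu,\pi y\rangle<0\}$. Identity (4.1) extends to all test functions. To see this, replace $\varphi(y)$ by $\varphi(\exp(-t\nu)y)$ and mollify on the left; both operations commute with $\mathfrak Y$.

In this section $C$ may depend on $w,a,g$, but the exponents may not. Apply Lemma 3.1 with $h=g$, $f=0$ and $\varepsilon$ so large that $g(\varepsilon)\ge|a(0)|$. For $x\in\overline D$ and $r\le1$ we get
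$$\int_{D_1(x)}G(|\mathfrak Yw|)\le CG\big((1+\|x\|)^\sigma\big),\qquad\operatorname*{osc}_{D_r(x)}w\le C(1+\|x\|)^\sigma r^{\tau_0},\tag{4.2}$$
where $\tau_0=\tau_0(\mathbb G,\delta,g_0,L)$.

### 4.1. The Euclidean estimate

Let $E$ be $\mathbb R^m$ or a half-space with $0\in\partial E$, and put $E_r=E\cap\{|x|<r\}$. The following is a special case of [A, Theorems 1.1 and 1.3]. The interior case goes back to [L2], and the boundary case with power growth to [L1].

**Theorem 4.2.** *Let $g$ satisfy (1.2) with $g(1)=1$. Let $a\in C(\mathbb R^m)\cap C^1(\mathbb R^m\setminus\{0\})$ satisfy (1.3) and $|a(0)|\le1$. Suppose that*
$$\int_{E_1}\langle a(\nabla w),\nabla\varphi\rangle=0\quad\text{for all }\varphi\in C_0^\infty(\{|x|<1\}),\qquad\int_{E_1}\big(|w|+G(|\nabla w|)\big)\le K .$$
*Then $\|\nabla w\|_{C^{0,\gamma}(E_{1/2})}\le C(m,\delta,g_0,L,K)$, where $\gamma=\gamma(m,\delta,g_0,L)>0$.*

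**Corollary 4.3.** *The same conclusion holds if $g\in\mathcal G$, $g(1)=1$, $a\in\mathcal M(g,L)$ and $|a(0)|\le1$.*

*Proof.* Averaging $g(\lambda t)$ over $\lambda\in[1,2]$ against a smooth weight and normalizing, we may assume that $g$ is smooth. Let $a_k(\xi)=\int a(P\xi)\,\omega_k(P)\,dP$, where $\omega_k$ are mollifiers on the space of $m\times m$ matrices, concentrating at the identity. Then $a_k$ is smooth off the origin. For large $k$ it satisfies (2.3), hence (1.3), with a constant depending on $\delta,g_0,L$. Also $|a_k(\xi)-a(\xi)|\le o(1)g(|\xi|)$.

Let $W_0$ be the closure of $C_0^\infty(\{|x|<1\})$ in $W^{1,G}(E_1)$. By monotone operator theory, the problem for $a_k$ has a solution $w_k\in w+W_0$. Testing with $w_k-w$ bounds $\int(|w_k|+G(|\nabla w_k|))$ in terms of $K$, and gives
$$\int_{E_1}\langle a_k(\nabla w_k)-a_k(\nabla w),\nabla w_k-\nabla w\rangle=\int_{E_1}\langle(a-a_k)(\nabla w),\nabla w_k-\nabla w\rangle\to0 .$$
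By (2.5) with $\xi=0$ and $\varepsilon=1$, we have $\nabla w_k\to\nabla w$ in $L^1$. It remains to apply Theorem 4.2 to $w_k$. ∎

With $\gamma$ from this corollary, we fix $\sigma>0$ such that
$$\sigma<\gamma,\qquad\sigma\,(3+g_0+Q/\tau_0)\le\vartheta:=\frac1{2(1+g_0)} .\tag{4.3}$$

### 4.2. Truncation of vertical differences

The subgroups $N_k=\exp(V_k\oplus\dots\oplus V_s)$ are normal, and $N_{s+1}$ is trivial. Translations by $N_2$ preserve $D$. The following is the main lemma.

**Lemma 4.4.** *Let $2\le k\le s$. If $w$ is invariant under $N_{k+1}$, then it is invariant under $N_k$.*

*Proof.* Fix $q\in\exp V_k$. Since $q$ is central modulo $N_{k+1}$, we have $w^q(x):=w(qx)=w(xq)$. As a left translate of $w$, the function $w^q$ satisfies (4.1) and (4.2). Put
$$v=w^q-w,\qquad W=1+|\mathfrak Yw|+|\mathfrak Yw^q|,\qquad U(t,R)=D_R\cap\{v>t\}.$$
We claim that, for every $t>0$ and all large $R$,
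$$|U(3t,R)|\le CR^{-\vartheta}|U(t,4R)|,\tag{4.4}$$
where $C$ may depend on $q$ and $t$ but not on $R$. We prove this in three steps, using the double truncation
$$f=\min\{(v-2t)^+,t\}.$$

*Step 1: the energy on a level set.* Let $\{x_i\}$ be a maximal $1$-separated subset of $U(2t,3R)$. The sets $D_1(x_i)$ cover $U(2t,3R)$, and $\int_{D_1(x_i)}G(W)\le CR^{\sigma(1+g_0)}$ by (4.2). Also by (4.2), we have $v>t$ on the disjoint sets $D_r(x_i)$, where $r=cR^{-\sigma/\tau_0}$. So there are at most $Cr^{-Q}|U(t,4R)|$ points $x_i$, and
$$J:=\int_{U(2t,3R)}G(W)\le CR^{\sigma(1+g_0+Q/\tau_0)}|U(t,4R)|.\tag{4.5}$$

*Step 2: a Caccioppoli inequality.* Let $\eta$ be a cut-off function between $B_{2R}$ and $B_{3R}$. Test the difference of the equations for $w^q$ and $w$ with $\eta f$. Since $0\le f\le t$ and $|a(\mathfrak Yw^q)-a(\mathfrak Yw)|\le CG(W)$, we get
$$\int_{D_{2R}\cap\{2t<v<3t\}}\langle a(\mathfrak Yw^q)-a(\mathfrak Yw),\mathfrak Yv\rangle\le\frac CR\,J .$$
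Now use (2.5) for $a$, with $\theta=R^{-2\vartheta}$, together with $W\le CG(W)$. This gives
$$\int_{D_{2R}}|\mathfrak Yf|\le C\big(\theta+\theta^{-g_0}R^{-1}\big)J\le CR^{-2\vartheta}J.\tag{4.6}$$

*Step 3: $f$ vanishes near every point.* There is a unit speed horizontal curve $\mathsf c:[0,l]\to\overline D$ from $0$ to a point of $qN_{k+1}$. In the half-space case, move from $0$ to $e=\exp(-T\nu)$ with $T$ large, then to $eq$ along the translate of a fixed curve from $0$ to $q$, and finally along a horizontal line to $eqe^{-1}$. As $D\cdot\overline D\subset D$, the curve $x\mathsf c$ stays in $D$ whenever $x\in D$.

The dilated curve $\Delta_{N^{1/k}}\mathsf c$ lies in $\overline D$ and ends in $q^NN_{k+1}$. Because $k\ge2$, its length is at most $lN^{1/2}$. Hence, for $x\in D_R$ and integers $1\le N\le R$, hypothesis (1.5) gives
$$\frac1N\sum_{i=0}^{N-1}v(xq^i)=\frac{w(xq^N)-w(x)}N\le CR^\sigma N^{-1/2}.$$
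Choose $N=\lceil C_1R^{2\sigma}\rceil$, with $C_1$ so large that the right side is at most $2t$. Then $f(xq^i)=0$ for some $i<N$. Since $f$ is invariant under $N_{k+1}$, for almost every $x\in D_R$ we have
$$f(x)\le\sum_{i<N}|f(xq^{i+1})-f(xq^i)|\le\sum_{i<N}\int_0^l|\mathfrak Yf|\big(xq^i\mathsf c(t')\big)\,dt' .$$
For large $R$ all these points lie in $D_{2R}$. Right translations preserve the measure, so
$$t\,|U(3t,R)|\le\int_{D_R}f\le CR^{2\sigma}\int_{D_{2R}}|\mathfrak Yf| .\tag{4.7}$$
The claim (4.4) follows from (4.5), (4.6), (4.7) and (4.3).

Fix an integer $I>Q/\vartheta$. Applying (4.4) $I$ times, we find
$$|U(3^It,R)|\le CR^{-I\vartheta}|D_{4^IR}|\longrightarrow0\qquad\text{as }R\to\infty.$$
Hence $v\le3^It$ in $D$. Since $t>0$ is arbitrary, $w(xq)\le w(x)$. The same holds for $q^{-1}$, and the lemma follows. ∎

### 4.3. Proof of Theorem 4.1

By Lemma 4.4 and downward induction, $w=w_0\circ\pi$ for a function $w_0$ on $E=\pi(D)$. Integrating out the higher layers in (4.1), we see that $\int_E\langle a(\nabla w_0),\nabla\varphi\rangle=0$ for all $\varphi\in C_0^\infty(\mathbb R^m)$. Covering $D_{CR}$ by unit balls and using (4.2), we get
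$$\int_{E_R}G(|\nabla w_0|)\le CR^mG(R^\sigma)\qquad(R\ge1).$$
Consider $R^{-1-\sigma}w_0(Rx)$, minus its mean value on $E_1$. For large $R$ it satisfies the hypotheses of Corollary 4.3, with $K$ independent of $R$, for the data $g(R^\sigma t)/g(R^\sigma)$ and $a(R^\sigma\xi)/g(R^\sigma)$. Scaling back gives $[\nabla w_0]_{C^{0,\gamma}(E_{R/2})}\le CR^{\sigma-\gamma}$. Letting $R\to\infty$ completes the proof. ∎

## 5. $C^{1,\alpha}$-regularity up to the boundary

### 5.1. Freezing the coefficients

We return to Theorem 1.1. By Corollary 3.2, we have a bound for $u$ in $C^{0,\tau}$ near $x_0$, for some $\tau\in(0,1]$. Let $\sigma$ be the exponent of Theorem 4.1 for the constant $2^{g_0}L_1$, and set
$$\beta=\min\Big\{\sigma,\frac{\alpha\tau}{4(1+g_0)}\Big\}.\tag{5.1}$$
For $x\in\overline\Omega$, define $a_x=A(x,u(x),\cdot)-\psi(x,u(x))\nu(x)$, which belongs to $\mathcal M(g,L_1)$.

Let $\varphi$ be a test function supported in $B_r(x)$. On $\Omega_r(x)$ we have
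$$|\psi(\cdot,u)-\psi(x,u(x))\langle\nu(x),\nu\rangle|\le Cr^{\alpha\tau}.$$
So (1.4) and (2.6)–(2.8) give
$$\Big|\int_\Omega\langle a_x(\mathfrak Xu),\mathfrak X\varphi\rangle\Big|\le C\int_\Omega\Big(r^{\alpha\tau}g(1+|\mathfrak Xu|)|\mathfrak X\varphi|+G(1+|\mathfrak Xu|)|\varphi|\Big).\tag{5.2}$$
Similarly, for a constant vector $e\perp\nu(x)$,
$$\Big|\int_\Omega\langle e,\mathfrak X\varphi\rangle\Big|\le C|e|\int_\Omega(r^\alpha|\mathfrak X\varphi|+|\varphi|).\tag{5.3}$$
If $B_r(x)$ does not meet $\Gamma$, then (5.3) holds for every $e$.

We define the excess
$$\mathcal E(x,r)=\min_{\xi\in\mathbb R^m}\Big\{\frac1r\operatorname*{osc}_{\Omega_r(x)}(u-\ell_{x,\xi})+r^{2\beta}(1+|\xi|)\Big\},$$
and let $\xi(x,r)$ be a minimizer. The second term will make the errors in (5.2) negligible. The choice $\xi=0$ shows that
$$r\,\mathcal E(x,r)\le Cr^\tau.\tag{5.4}$$
If $d(x,y)+r\le R$, then $\operatorname{osc}_{B_r(y)}(\ell_{x,\xi}-\ell_{y,\xi})\le CrR|\xi|$ by (G2). Together with (2.10), this yields
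$$|\xi(y,r)-\xi(x,R)|\le C\Big(\mathcal E(y,r)+\frac Rr\,\mathcal E(x,R)\Big).\tag{5.5}$$

### 5.2. The blow-up argument

**Proposition 5.1.** *Let $R_0$ be small and put $\varrho(x)=R_0-d(x,x_0)$. Then*
$$\varrho(x)^2\,\mathcal E(x,r)\le Cr^\beta\qquad\text{for }x\in\overline\Omega,\ 0<r\le\varrho(x),$$
*where $C$ depends only on the data and the $C^{0,\tau}$ bound for $u$.*

*Proof.* Suppose not. Then there are solutions $u_j$, of problems with data $g_j,A_j,B_j,\psi_j$ obeying the same bounds, and numbers $t_j>0$, such that
$$S_j=\sup\big\{\varrho(x)^2r^{-\beta}\mathcal E_j(x,r):x\in\overline\Omega,\ t_j\le r\le\varrho(x)\big\}\to\infty .$$
Each $S_j$ is finite by (5.4). Choose $(x_j,r_j)$ at which the value is at least $S_j/2$. Put $\varepsilon_j=\mathcal E_j(x_j,r_j)$, $\xi_j=\xi(x_j,r_j)$ and $\nu_j=\nu(x_j)$. We pass to subsequences freely.

*Step 1: rescaling.* By (5.4), $S_j\le C(\varrho(x_j)/r_j)^2$. So $\varrho(x_j)/r_j\to\infty$ and $r_j\to0$. Consequently, for fixed $R,N\ge1$ and large $j$,
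$$\mathcal E_j(y,Rr_j)\le4R^\beta\varepsilon_j\qquad\text{if }y\in\overline\Omega,\ d(y,x_j)\le Nr_j.\tag{5.6}$$

We work in the chart $\Theta_{x_j,r_j}$. Let $\Omega^j$, $\mathfrak X^j$ and $\mu_j$ be the images of $\Omega$, $r_j\mathfrak X$ and Lebesgue measure, the last normalized so that its density tends to $1$ locally uniformly. Integrals over $\Omega^j$ are taken with respect to $\mu_j$. Define
$$v_j=\frac{u_j-u_j(x_j)-\ell_{x_j,\xi_j}}{\varepsilon_jr_j},\qquad T_j=1+|\mathfrak X^jv_j| .$$
By (5.5) and (5.6), the $v_j$ are uniformly bounded on bounded sets.

Since $\rho\in C^{1,\alpha}$, the functions $\rho_j=\rho/(r_j|\mathfrak X\rho(x_j)|)$ satisfy $\rho_j(y)=\rho_j(0)-\langle\nu_j,\pi y\rangle+o(1)$ locally uniformly. We may assume $\nu_j\to\nu_\infty$ and $\rho_j(0)\to t_0\in[0,\infty]$. Let $D=\{\langle\nu_\infty,\pi y\rangle<t_0\}$. Every compact subset of $D$ lies in $\Omega^j$ for large $j$, and every limit of points of $\Omega^j$ lies in $\overline D$.

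*Step 2: the rescaled equation.* Let $\kappa_j,h_j,b_j$ be given by Lemma 2.1 for $a_{x_j}$, $\xi_j$ and $\varepsilon_j$. By the definition of the excess, $1+|\xi_j|\le r_j^{-2\beta}\varepsilon_j$. Hence (2.1) gives, for $T\ge1$,
$$\begin{aligned}g_j(1+|\xi_j|+\varepsilon_jT)&\le Cr_j^{-2\beta g_0}\kappa_j\,h_j(T),\\ G_j(1+|\xi_j|+\varepsilon_jT)&\le Cr_j^{-2\beta(1+g_0)}\varepsilon_j\kappa_j\,H_j(T).\end{aligned}\tag{5.7}$$
By (G2), we have $\mathfrak Xu_j=\xi_j+\varepsilon_j(\mathfrak X^jv_j+z_j)$, with $|z_j|\le Cr_j^{1-2\beta}$ on bounded sets. So (2.4) yields
$$\big|\kappa_j^{-1}\big(a_{x_j}(\mathfrak Xu_j)-a_{x_j}(\xi_j)\big)-b_j(\mathfrak X^jv_j)\big|\le o(1)h_j(T_j).$$

Put $c_j=\kappa_j^{-1}\langle a_{x_j}(\xi_j),\nu_j\rangle$ if $D\ne\mathbb G$, and $c_j=0$ otherwise. We use (5.2), and also (5.3) with $e=a_{x_j}(\xi_j)-\kappa_jc_j\nu_j$, for which $|e|\le Cg_j(1+|\xi_j|)$. Multiply both by $r_j/\kappa_j$ and insert (5.7). By (5.1) and (5.4),
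$$r_j^{\alpha\tau-2\beta g_0}\to0,\qquad r_j^{1-2\beta(1+g_0)}\varepsilon_j\to0 .$$
Therefore, for test functions supported in a fixed bounded set,
$$\Big|\int_{\Omega^j}\langle b_j(\mathfrak X^jv_j)+c_j\nu_j,\mathfrak X^j\varphi\rangle\Big|\le o(1)\int_{\Omega^j}\big(h_j(T_j)|\mathfrak X^j\varphi|+H_j(T_j)|\varphi|\big).\tag{5.8}$$

*Step 3: the fluxes $c_j$ are bounded.* Let $D\ne\mathbb G$, and write $I_j(\varphi)=\int_{\Omega^j}\langle\nu_j,\mathfrak X^j\varphi\rangle$. By (2.8), the $S$-measure of a ball of radius $r$ is at most $Cr^{Q-1}$. So (2.7) gives $|I_j(\varphi)|\le C\sup|\varphi|$ for $\varphi$ supported in a fixed bounded set.

Fix $\eta\in C_0^\infty(\mathbb G)$ with $0\le\eta\le1$, not identically zero on $\partial D$. Then
$$I_j(\eta^{1+g_0})\to\int_{\partial D}\eta^{1+g_0}\,dS>0 .$$
Let $J_j=\int_{\Omega^j}\eta^{1+g_0}H_j(T_j)$. Testing (5.8) with $\eta^{1+g_0}v_j$ and using (2.2) and (2.4), we get
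$$J_j\le C(1+|c_j|).$$
Testing with $\eta^{1+g_0}$, we get for every $\theta>0$
$$|c_j|\le C\int_{\Omega^j}\eta^{g_0}h_j(T_j)+o(1)J_j\le(\theta+o(1))J_j+C_\theta .$$
For small $\theta$ these two inequalities bound $c_j$. We may assume $c_j\to c_\infty$.

*Step 4: passage to the limit.* By (5.8), Step 3 and Remark 2.2, the rescaled form of Lemma 3.1 applies to $v_j$, with $h=h_j$ and $\varepsilon=1$. Thus, on bounded sets, $\int_{\Omega^j}H_j(T_j)$ is bounded and the $v_j$ are uniformly Hölder continuous for $d_j$. By (G3) and a diagonal argument, there is $v\in C(\overline D)$ such that
$$v_j(y_j)\to v(y)\qquad\text{whenever }\Omega^j\ni y_j\to y .\tag{5.9}$$
Moreover, $\mathfrak X^jv_j\rightharpoonup\mathfrak Yv$ in $L^{1+\delta}_{\rm loc}(D)$. For each $N$, $\min\{h_j,N\}\to\min\{h,N\}$ uniformly. Lower semicontinuity of convex integrals, followed by $N\to\infty$, shows that $\mathfrak Yv\in L^H$ on bounded subsets of $D$.

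Strong convergence follows from the usual monotonicity argument. Take $0\le\eta\in C_0^\infty(D)$ and a smooth function $\phi$, and test (5.8) with $\eta(v_j-\phi)$. The term with $c_j$ tends to zero, and we obtain
$$\begin{aligned}\limsup_j\int_{\Omega^j}\eta\,\langle b_j(\mathfrak X^jv_j)&-b_j(\mathfrak X^j\phi),\mathfrak X^j(v_j-\phi)\rangle\\ &\le C\sup_{\operatorname{supp}\eta}|v-\phi|+\int\eta\,|b(\mathfrak Y\phi)|\,|\mathfrak Y(v-\phi)| .\end{aligned}$$
The right side tends to zero as $\phi$ runs through the group mollifications of $v$. By (2.5), it follows that $\mathfrak X^jv_j\to\mathfrak Yv$ in $L^1_{\rm loc}(D)$.

Since $h_j(T)^{1+1/g_0}\le CH_j(T)$ for $T\ge1$, the fields $b_j(\mathfrak X^jv_j)$ are equi-integrable on bounded parts of $\Omega^j$, up to the boundary. So (5.8) passes to the limit for every $\varphi\in C_0^\infty(\mathbb G)$. With $\zeta_0$ and $\bar g$ from Lemma 2.1, the function $w=v+\langle\zeta_0,\pi y\rangle$ satisfies (4.1) for
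$$a=b(\cdot-\zeta_0)+c_\infty\nu_\infty\in\mathcal M(\bar g,2^{g_0}L_1).$$

*Step 5: the contradiction.* Let $y\in\overline D$, and take $x_j'\in\Omega$ whose images in the charts tend to $y$. Sum (5.5) and (5.6) over dyadic radii between $r_j$ and $C(1+\|y\|)r_j$, at both centres $x_j$ and $x'_j$. For large $j$ this gives
$$|\xi(x_j',2r_j)-\xi_j|\le C(1+\|y\|)^\beta\varepsilon_j,$$
with $C$ independent of $y$. By (5.6), (G2), (G3) and (5.9), we conclude that $\operatorname{osc}_{D_2(y)}v\le C(1+\|y\|)^\beta$. As $\beta\le\sigma$, Theorem 4.1 shows that $v-\langle\zeta,\pi y\rangle$ is constant for some $\zeta\in\mathbb R^m$.

Using $\xi_j+\varepsilon_j\zeta$ as a competitor in $\mathcal E_j(x_j,r_j)$, we get from (5.9)
$$1\le o(1)+r_j^{2\beta}(1+|\xi_j|)/\varepsilon_j.\tag{5.10}$$
On the other hand, for fixed $R\geq1$, (5.6) and (5.5) give
$$(Rr_j)^{2\beta}\big(1+|\xi(x_j,Rr_j)|\big)\le4R^\beta\varepsilon_j,\qquad|\xi(x_j,Rr_j)-\xi_j|\le C_R\,\varepsilon_j .$$
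Hence the upper limit of the right side of (5.10) is at most $4R^{-\beta}$. For large $R$ this is a contradiction. ∎

*Proof of Theorem 1.1.* By Proposition 5.1, $\mathcal E(x,r)\le Cr^\beta$ for $x\in\overline\Omega\cap B_{R_0/2}(x_0)$ and $r\le R_0/2$. In particular $|\xi(x,R_0/2)|\le C$. By (5.5), $\xi(x,r)$ has a limit $\xi(x)$ as $r\to0$, and
$$|\xi(x,r)-\xi(x)|\le Cr^\beta,\qquad|\xi(x)|\le C,\qquad|\xi(x)-\xi(y)|\le Cd(x,y)^\beta .$$
It follows that, for $x,y\in\overline\Omega$ near $x_0$,
$$|u(y)-u(x)-\ell_{x,\xi(x)}(y)|\le Cd(x,y)^{1+\beta}.$$
Differentiating along the integral curves of the $X_i$, we find $\mathfrak Xu=\xi$ in $\Omega$ near $x_0$.

The last estimate also shows that $u$ is Lipschitz near $x_0$. We may therefore repeat the argument with $\tau=1$, and then (5.1) gives an exponent with the stated dependence. A covering of $K$ finishes the proof. ∎

### 5.3. Concluding remarks

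1. Theorem 1.1 includes the Robin and Steklov conditions $\psi=c(x)|u|^{p-2}u$ with Hölder continuous $c$.
2. On a smooth domain, the characteristic set is closed and has zero surface measure [D]. So $\mathfrak Xu$ is Hölder continuous near almost every boundary point.
3. We do not claim that $\beta$ is optimal, and we do not determine which characteristic points are regular.

## Appendix

*Proof of Theorem 1.3 (1).* After replacing $t+xy/2$ by $t$, the vector fields become $\partial_x$ and $x\partial_t+\partial_y$. By (2.9), it suffices to find a solution independent of $y$. So we consider $\mathfrak X=(\partial_x,x\partial_t)$ on $\mathcal O=(-1,1)^2$, with $\Omega=\{t>-x^2\}$.

Let $W_0$ be the closure of the test functions in $HW^{1,p}(\Omega)$. Every maximal segment $t=\text{const}$ in $\Omega$ reaches $|x|=1$, so $\|\varphi\|_p\le C\|\partial_x\varphi\|_p$ on $W_0$. Hence $\int_\Omega|\mathfrak Xu|^p$ has a unique minimizer $u$ in $x+W_0$. It is a weak solution, it satisfies $|u|\le1$ by truncation, and it is odd in $x$ by uniqueness.

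By oddness, $\varphi=(x-u)^+\mathbf 1_{\{x>0\}}$ belongs to $W_0$. Also
$$\int_\Omega\langle A(\mathfrak Xx),\mathfrak X\varphi\rangle=\int_\Omega\partial_x\varphi=-\int_{-1}^0\varphi(\sqrt{-t},t)\,dt\le0 .$$
Subtracting the equation for $u$ and using monotonicity, we get $\varphi=0$. Thus $u\ge x$ for $x>0$.

Suppose that $\mathfrak Xu\to\xi$ at the origin. Since $u(0,t)=0$ for almost every $t>0$, we have $\xi_1\ge1$. Test the equation with $\phi(x/r,t/r^2)$, where $\phi\in C_0^\infty(\mathbb R^2)$, and let $r\to0$. This gives
$$0=\int_{\{t>-x^2\}}(\xi_1\partial_x\phi+\xi_2x\partial_t\phi)=-(2\xi_1+\xi_2)\int x\,\phi(x,-x^2)\,dx .$$
So $\xi_2\le-2$, and $x\partial_tu\le-1$ near the origin. Integrating over $0<t<t_0$ for small $x>0$ contradicts $|u|\le1$. ∎

*Proof of Theorem 1.3 (2).* We look for a homogeneous solution, as Jerison [J1] did for the Dirichlet problem. In this proof $s=(x^2+y^2)/4$ and $\lambda\in\mathbb C$. For $U=(x+iy)h(s,t)$, the equation $X_1^2U+X_2^2U=0$ and the Neumann condition become
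$$s(h_{ss}+h_{tt})+2h_s+ih_t=0\ \ \text{for }t>0,\qquad ih+2sh_t=0\ \ \text{for }t=0.\tag{A.1}$$
Take
$$h(s,t)=\int_{-1}^1(t+is\theta)^\lambda\,k(\theta)\,d\theta,\qquad k(\theta)=\frac{1-\theta}{\sqrt{1-\theta^2}} .$$
Since $((1-\theta^2)k)'=-(2\theta+1)k$, an integration by parts gives the first equation of (A.1). Deforming the contour into the lower half-plane near $\theta=0$, we see that $h$ is smooth up to $\{t=0,\ s>0\}$, with boundary values that are entire in $\lambda$.

Let
$$I(\lambda)=\int_0^1\frac{\theta^\lambda\,d\theta}{\sqrt{1-\theta^2}}=\frac{\sqrt\pi}2\,\frac{\Gamma(\frac{\lambda+1}2)}{\Gamma(\frac\lambda2+1)},$$
so that $\lambda I(\lambda-1)=(\lambda+1)I(\lambda+1)$. For $\operatorname{Re}\lambda>1$, and then by continuation for $\operatorname{Re}\lambda>-1$, we compute at $t=0$
$$ih+2sh_t=2s^\lambda\Big[i(2\lambda+1)\cos\tfrac{\pi\lambda}2\,I(\lambda)+(2\lambda+3)\sin\tfrac{\pi\lambda}2\,I(\lambda+1)\Big].$$
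The reflection and product formulas for the Gamma function give
$$\tan\tfrac{\pi\lambda}2\,\frac{I(\lambda+1)}{I(\lambda)}=\frac\lambda{1-\lambda}\prod_{l\ge2}\Big(\frac{l-\lambda}{l+\lambda}\Big)^{(-1)^l}.$$
So for $|\lambda|\le1/2$ the boundary condition is equivalent to
$$i(2\lambda+1)(1-\lambda)+3\lambda e^{\omega(\lambda)}=0,\qquad\omega(\lambda)=\log\Big(1+\frac{2\lambda}3\Big)-\sum_{l\ge2}(-1)^l\log\frac{l+\lambda}{l-\lambda}.\tag{A.2}$$

We have $\omega(0)=0$ and $\omega'(0)=2\log2-4/3\in(0,0.054)$. For $j\ge2$, the $j$-th Taylor coefficient of $\omega$ has modulus at most $(2/3)^j/j$. For odd $j\ge3$ this uses $0<2\sum_{l\ge2}(-1)^ll^{-j}\le(2/3)^j$. Therefore, on $|\lambda|\le1/2$,
$$|\omega|\le0.027+\log\tfrac32-\tfrac13<0.1,\qquad|3\lambda(e^\omega-1)|<0.16 .$$
On the other hand,
$$i(2\lambda+1)(1-\lambda)+3\lambda=-2i(\lambda-\lambda_+)(\lambda-\lambda_-),\qquad\lambda_\pm=\frac{1-3i\pm\sqrt3\,(1-i)}4 .$$
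The disc $|\lambda-\lambda_-|\le1/8$ lies in $\{|\lambda|<1/2,\ \operatorname{Re}\lambda<0\}$. On its boundary, this polynomial has modulus at least $\frac14\big(\frac{\sqrt6}2-\frac18\big)>0.27$. By Rouché's theorem, (A.2) has a root $\lambda$ in the disc, and so $-1/2<\operatorname{Re}\lambda<0$.

For this root, $U$ is homogeneous of degree $1+2\lambda$. Hence $U$ is locally bounded, and $|\mathfrak XU|\le C\|\cdot\|^{2\operatorname{Re}\lambda}$ is locally square integrable. By (A.1) and (2.7), $U$ is a weak solution away from the origin. A cut-off function removes the origin, because $r^{-1}\int_{\Omega\cap B_r}|\mathfrak XU|\to0$. Finally, $\mathfrak XU(0,0,t)=\pi t^\lambda(1,i)$. So $u=\pi^{-1}\operatorname{Re}U$ has the required properties, with $\gamma=-\operatorname{Re}\lambda$. ∎
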